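\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbf C}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\subpart}[2]{\medskip\noindent #1) \textbf{#2}\par\nopagebreak\smallskip}
\newtheorem*{thm}{Theorem}
\newtheorem*{corA}{Corollary 1}
\newtheorem*{corB}{Corollary 2}
\newtheorem*{fact}{Fact}
\newtheorem*{growth}{Growth lemma}
\newtheorem*{cusp}{Cusp lemma}
\newtheorem*{slope}{Slope lemma}
\newtheorem*{geom}{Geometric lemma}
\newtheorem*{anal}{Analytic lemma}
\title[Reducible curves with hyperbolic complement]{Reducible curves with hyperbolic complement\\ in an almost complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

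\begin{document}

\begin{abstract}
Let $C$ be a normal crossing union of at least two smooth curves in a tame almost complex projective plane. We prove that the complement of $C$ is hyperbolic if and only if no rational curve meets $C$ in at most two points. For every such structure, the complement is therefore hyperbolic when $C$ is generic of total degree at least five. This bound is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $J$ be a smooth almost complex structure on $P^2=P^2(\C)$, tamed by the Fubini--Study form $\omega$. A \emph{J-disc} is a J-holomorphic map from the unit disc. A \emph{Brody curve} is a non-constant J-holomorphic map from $\C$ with bounded derivative. An open subset of $P^2$ is \emph{hyperbolic} if the Kobayashi--Royden pseudometric defined by its J-discs \cite{KO} is non-degenerate. It is \emph{hyperbolically embedded} if, better, the derivatives of these discs at the origin are uniformly bounded.

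Duval \cite{D1} proved that the complement of five J-lines in general position is hyperbolic. Debalme and Ivashkovich \cite{DI} had shown this property to be open. Saleur \cite{Sa} then obtained the theorems of Borel and Bloch for four J-lines, and Duval \cite{D2} Cartan's second main theorem. Recently Huynh and Chen \cite{HC} showed that a Brody curve omitting two J-lines has linear area growth. All these results concern lines.

For the standard structure, curves of higher degree have been much studied, and the problem gets harder as the number of components drops. The case of three components is well understood \cite{DSW,BD,DL,NWY}. For two components of degrees $d_1\le d_2$, hyperbolicity is known for \emph{generic} pairs when $d_1\ge3$, when $d_1=2$ and $d_2\ge5$, and when $d_1=1$ and $d_2\ge8$ (Rousseau \cite{Ro}, Hou--Wang--Xie \cite{HWX}, Xie--Zhao \cite{XZ}). The preprint \cite{Ko} announces it for almost every curve of degree at least $5$, a statement which leaves out the null set of reducible curves.

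\medskip
We treat all $J$ and all degrees. A \emph{configuration} is a union $C=C_1\cup\dots\cup C_q$ of $q\ge2$ smooth compact connected J-curves, meeting transversally and without triple point. Write $d_i$ for the degree of $C_i$, and put $d=\sum d_i$ and $Y=P^2\setminus C$. A \emph{special sphere} is a non-constant J-holomorphic map $h:P^1\to P^2$ with $h^{-1}(C)\subset\{0,\infty\}$. It is the obvious obstruction to hyperbolicity, and we show that there is no other.

\begin{thm}
If a Brody curve avoids the configuration $C$, then $C$ admits a special sphere.
\end{thm}

\begin{corA}
The complement $Y$ is hyperbolic if and only if $C$ admits no special sphere. In that case $Y$ is hyperbolically embedded.
\end{corA}

A special sphere meets every component of $C$, so there is none when $q\ge5$. This contains the theorem of \cite{D1}.

\begin{corB}
Fix any $J$ and any degrees $d_1,\dots,d_q$ with $q\ge2$. If $d\ge5$, the configurations with hyperbolic complement form an open set of full measure in the manifold of all configurations of these degrees. If $d\le4$, there are none.
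\end{corB}

To our knowledge the theorem is new for two components even when $J$ is standard, and so is Corollary 2 in the bidegrees $(1,4)$, $(1,5)$, $(1,6)$, $(1,7)$, $(2,3)$, $(2,4)$. One would like the same criterion for an irreducible curve. We do not prove it.

\medskip
The proof is dynamical. A Brody curve avoiding $C$ turns out to consist of a strip and two ends, one tending to $C_1$ and the other to $C_2$. Translation along the strip acts on a compact family of such curves, and its periodic points give special spheres. Suppose that two curves of the family stay close along a half-strip. Their normal distance, measured with a suitable $2$-form, is then almost holomorphic in a sector of angle $3\pi/2$. Since $d>3$, it decays exponentially in both ends, and this forces it to vanish. So the dynamics is positively expansive, which is impossible without periodic points. The main difficulty is that the distance acquires poles near cusps. We show that these do no harm for pairs that are typical for an invariant measure.

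The concluding step adapts a classical argument on expansive systems (see \cite{BL}). The growth estimate uses the tangent disc method of \cite{Er,CD}, which is also that of \cite{HC}. Corollary 2 rests on a first-order argument in the manner of Clemens and Xu. For the standard structure, the absence of special spheres for very general $C$ is due to Xi Chen \cite{Ch}.

\section{Preliminaries}

We freely use the basic theory of J-curves \cite{AL,Gr,MS}: elliptic regularity, positivity of intersections, removal of singularities, Gromov compactness, and the local factorisation of a J-disc through an injective one. Lines have area $1$, and $|v|^2=\omega(v,Jv)$. We write $f'$ for the derivative of $f$ in the real direction, and $\partial\Psi$, $\db\Psi$ for the J-linear and antilinear parts of $d\Psi$. The letters $K$ and $c$ denote large and small positive constants, which may change from line to line.

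If $d\le4$, some J-line is special. For $d\le3$, take a line through a node, not contained in $C$. For $d=4$, take the tangent at a node to a component of degree at least $2$, or a diagonal if $C$ consists of four lines. \emph{From now on $d\ge5$.} The curve $C_i^*$ obtained from $C_i$ by removing the nodes of $C$ then has $d_i(d-d_i)\ge4$ punctures, so it is hyperbolic.

\subpart{a}{Equations.}

An \emph{equation} of a piece of smooth J-curve is a smooth function $\Psi$ vanishing exactly on it, whose differential along it is non-zero and J-linear. Then $\db\Psi=\Psi\alpha+\bar\Psi\beta$ for smooth $1$-forms $\alpha,\beta$. Hence, for every J-disc $f$,
\begin{equation}\label{eq}
|\db(\Psi\circ f)|\le K|f'|\,|\Psi\circ f|.
\end{equation}

Such inequalities are handled by the \emph{similarity principle}. Let $s\not\equiv0$ be continuous and smooth off a discrete set, with $|\db s|\le A|s|$ and $A\in L^2_{loc}$. Then $s=e^EF$, where $E\in W^{1,2}_{loc}$ solves $\db E=\db s/s$ and $F$ is holomorphic. (The discrete set is removable because $e^{-E}\in L^2_{loc}$, by Trudinger's inequality.) The function $E$ is continuous wherever $A$ is locally bounded. By zeros of $s$ we mean those of $F$. They are counted by winding numbers.

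\subpart{b}{Near the configuration.}

A smooth compact J-curve $D$ of degree $k$ is the zero set of a smooth section $\sigma_D$ of $\cO(k)$, with $|\sigma_D|\le1$, which is an equation in local frames. To get it, identify a tubular neighbourhood with the normal bundle and extend the tautological section (compare \cite{D2}).

For $\sigma_i=\sigma_{C_i}$ we make compatible choices. At each node, choose equations of the two branches, each holomorphic on the other branch. This is arranged by composing with diffeomorphisms of $(\C,0)$. Use them as coordinates, and choose tubular neighbourhoods $\pi_i:U_i\to C_i$ given near the nodes by these coordinates. Then $C_1$, say, is covered by finitely many charts $(x_1,x_2)$ of the following kind. The function $x_1$ is $\sigma_1$ in a local frame, and $x_2$ is a holomorphic coordinate of $C_1$ composed with $\pi_1$. In a chart centred at a node, $x_2$ is also the section of the other component in a local frame.

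The \emph{logarithmic coordinates} are $\ell_1=\log x_1$, together with $\ell_2=\log x_2$ at a node and $\ell_2=x_2$ elsewhere. By a), $J$ has bounded derivatives of all orders in these coordinates. Moreover, measured in them,
\begin{equation}\label{log}
\db\ell_1=O\big(|x_1|+|dx_2/d\ell_2|\big),\qquad \db\ell_2=O(|x_1|).
\end{equation}
Indeed the first estimate holds for any form which is bounded on $P^2$. The second holds because $\db x_2$ vanishes on $TC_1$, and at a node also at all points of $\{x_2=0\}$.

\begin{fact}
A non-constant entire curve which is a limit of J-discs in $Y$ lies in $Y$. There is a neighbourhood $U$ of $C$ such that $|f'(0)|\le K$ for all J-discs $f$ in $U\setminus C$.
\end{fact}

As in \cite{D1}, positivity of intersections shows that the limit avoids each component or lies in it. It cannot lie in the hyperbolic curve $C_i^*$. If the second assertion failed, Brody's lemma \cite{KO} would produce such a limit inside $C$.

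\subpart{c}{Growth.}

Let $f$ be a Brody curve in $Y$. The constants below depend only on a bound for $|f'|$. The bundle $f^*\cO(1)$, with the induced connection, has a holomorphic frame $e$, and $H=-\log|e|$ satisfies $\Delta H=2\pi|f'|^2$. Write $\sigma_D\circ f=s_De^k$, so that $|\db s_D|\le K|f'||s_D|$. Put
\[
v_D=-\log|\sigma_D\circ f|=kH-\log|s_D|\ge0 .
\]
For $v_i=v_{C_i}$ this gives
\begin{equation}\label{PL}
\Delta v_i=2\pi d_i|f'|^2+\operatorname{div}b_i,\qquad |b_i|\le K|f'|.
\end{equation}
Let $\rho$ be the distance to $f^{-1}(P^2\setminus U)$. By the Fact this set is non-empty, and
\begin{equation}\label{schwarz}
|f'|\le K/(1+\rho).
\end{equation}

\begin{growth}
We have $v_i\le K(1+\rho)$. In logarithmic coordinates, $f$ has bounded derivatives of all orders. The area $\cA(z,r)$ of $f$ on the disc $D(z,r)$ is at most $Kr$.
\end{growth}

\begin{proof}
Fix $r_0>0$ such that $f$ maps $\{\rho\le r_0\}$ into a fixed compact subset of $Y$. Let $\rho(z)>r_0$ and $B=D(z,\rho(z))$. On a radius of $B$ ending in $\{\rho=0\}$, let $w$ be the point at distance $r_0$ from $\partial B$. Let $G$ be the Green function of $B$, $\delta$ the distance to $\partial B$, and $P\ge0$ the harmonic extension of $v_i|_{\partial B}$. By \eqref{PL} and \eqref{schwarz},
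\[
|v_i-P|(a)\le K\int_B\Big(\frac{G(a,\cdot)}{(1+\delta)^2}+\frac{|\nabla G(a,\cdot)|}{1+\delta}\Big).
\]
At $a=z$ this is $O(1+\rho(z))$. At $a=w$ it is bounded. Indeed, for $|\xi-w|\ge1$ we have $G(w,\xi)\le K\delta(\xi)|\xi-w|^{-2}$ and $|\nabla G(w,\xi)|\le K|\xi-w|^{-2}$, while the integral of $(1+\delta)^{-1}$ over $B\cap D(w,r)$ is $O(r\log r)$. So $P(w)\le K$, and Harnack's inequality gives $P(z)\le K\rho(z)$. This proves the first assertion.

If $f(z)$ is near $C$, then $f$ stays in one chart on a disc of radius $c(1+\rho(z))$ about $z$. There $\ell_k\circ f$ has real part $O(1+\rho(z))$, and its $\db$ is $O(1/(1+\rho(z)))$. On the half-size disc it is therefore the sum of a holomorphic function with bounded derivative and a uniformly H\"older Cauchy transform. Elliptic regularity gives the second assertion. In particular $v_i$ is Lipschitz, and integrating \eqref{PL} over $D(z,r)$ gives the third.
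\end{proof}

If $|a|\le K|f'|$, we solve $\db E=a$ by $E(z)=\frac1\pi\int a(\xi)\big(\frac1{z-\xi}+\frac1\xi\big)$. A dyadic decomposition and the Cauchy--Schwarz inequality give
\begin{equation}\label{cauchy}
|E(z)-E(w)|\le K\sum_{r\in2^{\mathbf Z}}\min\Big(1,\frac{|z-w|}r\Big)\Big(\sqrt{\cA(z,r)}+\sqrt{\cA(w,r)}\Big)\le K|z-w|^{1/2}.
\end{equation}

\subpart{d}{Cusps.}

A chart $(x,y)$ is \emph{vertical} if the discs $x=\text{const}$ are J-curves on which $y$ is holomorphic. Pencils of J-lines provide such charts at any point, with any prescribed complex vertical direction. In a suitably oriented vertical chart, $x\circ f$ is quasiregular for every J-disc $f$. If $y=b(x)$ is a sheet of a J-curve, the form $\db(y-b(x))$ kills vertical vectors and vanishes along the sheet. So
\begin{equation}\label{sheet}
|\db(y-b(x))|\le K|y-b(x)|\,(1+|db|)\,|dx|.
\end{equation}

Suppose that $x\circ g$ is proper over a disc, with sheets $b_1,\dots,b_m$, and put $P_g=\prod(y-b_j(x))$. For a J-disc $f$ over the same disc, $s=P_g\circ f$ satisfies $|\db s|\le A|s|$ with $A=K|d(x\circ f)|\sum(1+|db_j|)$. By quasiregularity and change of variables, $\|A\|_{L^2}$ is bounded in terms of the degrees of $x\circ f$ and $x\circ g$ and the area of $g$.

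Let now $f$ be an injective germ with a critical point of multiplicity $m\ge2$, lying over $x=0$, with non-vertical tangent. After a real linear change of $x$, we may assume that $dx$ is J-linear at the cusp. Then $x\circ f=t^m$ for a $C^1$ coordinate $t$, and the slopes $|db_j|$ are bounded. By \eqref{sheet} and the similarity principle, the difference of two sheets vanishes to a finite order in $t$. This order exceeds $m$ because the sheets are tangent. So the fibre of $f$ over $x$ has diameter comparable to $|x|^{p/m}$ for an integer $p>m$.

\begin{cusp}
Let $f$ be as above, and let J-discs $g_n$ converge to $f$. Suppose that $x\circ g_n$ has a single critical point, of local degree $m$, with value $c_n$. Suppose also that, over a fixed disc and uniformly in $n$, the slopes of $g_n$ are bounded and its fibres have diameter comparable to $|x-c_n|^{p/m}$. On a small circle $|t|=r$, let $\theta_n$ be the difference in $y$ between $f$ and the sheet of $g_n$ converging to it. For large $n$, if $\theta_n$ has no zero on the circle, its winding number is non-negative.
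\end{cusp}

\begin{proof}
Suppose the winding number is negative for infinitely many $n$. Then $c_n\ne0$, since otherwise $\theta_n$ extends to the disc and the similarity principle applies. In any case $\theta_n$ extends to the annulus $|x|>|c_n|$, and its winding number remains negative on all inner circles where it is defined. The other sheets of $g_n$ stay away from $f$ on $|t|=r$. So $P_{g_n}\circ f$ has a bounded number of zeros.

Put $x=c_nX$ and divide $y$ by $c_n^{p/m}$. Index the sheets of $f$ by the roots of $\tau^m=X$, and those of $g_n$ by the roots of $u^m=X-1$. Work over a disc avoiding $0$ and $1$. By \eqref{sheet}, the difference between one sheet and any other is $e^{o(1)}$ times a holomorphic function of a conformal coordinate on the first sheet. These coordinates can be chosen to converge to $X$, as the dilatations tend to $0$.

After extraction, the differences between sheets of the same curve thus converge to entire functions of $\tau$ or $u$. These are bounded by $K|\tau|^p$ or $K|u|^p$, hence are monomials. Let $\Theta_n$ be the difference of the mean heights of the two curves. The difference between the sheet $\tau$ of $f$ and the sheet $u$ of $g_n$ is then
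\[
\theta_n(\tau,u)=\Theta_n(X)+\alpha\tau^p-\beta u^p+o(1).
\]
The lower bound on diameters shows that $\beta\ne0$ and that $m$ does not divide $p$. The original $\theta_n$ is the branch $u=\tau(1-\tau^{-m})^{1/m}$.

We may assume that the zeros of the $\theta_n(\tau,u)$ accumulate only over a finite set $\Gamma\supset\{0,1\}$. Let $\epsilon=e^{2i\pi/m}$. Locally off $\Gamma$, the quotient $\theta_n(\tau,u)/\theta_n(\tau,\epsilon u)$ omits $0,1,\infty$, and is holomorphic up to a factor $e^{o(1)}$. These quotients form a normal family: otherwise Zalcman's rescaling and Rouch\'e's theorem would give a non-constant entire function omitting $0$ and $1$. A limit omits $1$ or is identically $1$. Moreover the difference of numerator and denominator tends to $\beta(\epsilon^p-1)u^p\ne0$. So, after extraction, $\Theta_n$ converges off $\Gamma$, either to $\infty$ or to a holomorphic function $\Theta$.

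In the first case, on a large circle the $m$ factors of $P_{g_n}\circ f$ have the same winding number. It is therefore non-negative, a contradiction.

In the second case $P_{g_n}\circ f$ is bounded on circles around the points of $\Gamma$, hence inside them. So is $\Theta_n$, and $\Theta$ is entire. Each branch of $\theta=\Theta(\tau^m)+\alpha\tau^p-\beta u^p$ near infinity has finitely many zeros, and two branches differ by a non-zero function meromorphic at infinity. By Picard's theorem $\Theta$ is a polynomial. On the original branch, the coefficient of $\tau^{p-m}$ in $\theta$ is $\beta p/m\ne0$, because $m$ does not divide $p-m$. As $p>m$, the winding number on large circles is positive. This is again a contradiction.
\end{proof}

\section{Proof of the theorem}

Suppose that $f$ is a Brody curve in $Y$ and that there is no special sphere. The quotient $\varphi=\sigma_2^{d_1}/\sigma_1^{d_2}$ is a smooth function $Y\to\C^*$. Let $\zeta_f$ be a logarithm of $\varphi\circ f$. It is Lipschitz and $|\db\zeta_f|\le K|f'|$. Subtracting a solution $E$ as in \eqref{cauchy} leaves an entire function of linear growth, hence an affine function. Call its derivative the \emph{slope}.

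\begin{slope}
The components can be numbered so that the slope is not zero.
\end{slope}

We postpone the proof to f), and reparametrise $f$ so that the slope is $1$.

\subpart{a}{A compact family.}

For $K_0$ large, $f$ belongs to the translation invariant family $\cF$ of J-holomorphic maps $g:\C\to Y$ such that
\begin{equation}\label{fam}
|g'|\le K_0,\qquad |\zeta_g(z)-\zeta_g(w)-(z-w)|\le K_0|z-w|^{1/2}.
\end{equation}
This family has three properties, all uniform in $g$.

\smallskip
(i) \emph{We have $|g'|\le K/(1+|\re\zeta_g|)$, and $d\zeta_g$ tends to the identity as $|\re\zeta_g|\to\infty$.}

Since $\re\zeta_g=d_2v_1-d_1v_2$, the first assertion follows from the growth lemma and \eqref{schwarz}. For the second, translates of $\zeta_g$ along which $|\re\zeta_g|\to\infty$ subconverge in $C^1$, up to constants. The limit is entire and satisfies \eqref{fam}, so it is $z$.

Fix $M$ large. As $\zeta_g$ is proper of degree $1$, it is a diffeomorphism above the two half-planes $|\re\zeta|>M-1$. We call these two parts of $\C$ the \emph{ends} of $g$, and $\{|\re\zeta_g|\le M+3\}$ its \emph{strip}.

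\smallskip
(ii) \emph{The strip is mapped into a fixed compact subset of $Y$.}

It suffices to bound $\rho$ on $\{\re\zeta_g=0\}$. Suppose that $\re\zeta_{g_n}(0)=0$ and $\rho_n=\rho(0)\to\infty$. The functions $(v_1+v_2)(\rho_nz)/\rho_n$ subconverge to a Lipschitz function $V\ge c|\re z|$. The rescaled sets $\{\rho=0\}$ accumulate only on the half-lines $\pm i[1,\infty)$. They accumulate at one of their tips, say $i$, and so $V(i)=0$. By \eqref{PL} and \eqref{schwarz}, $V$ is harmonic off these half-lines, and hence positive there. Comparison with a square root near the tip gives $V(i-it)\ge c\sqrt t$ for small $t>0$. This is absurd for a Lipschitz function.

\smallskip
(iii) \emph{Elements of $\cF$ are locally injective. Two of them whose germs at $0$ have the same image are equal.}

Let $g_1,g_2$ be two such elements, possibly equal. Normalising the union of their images gives a connected Riemann surface $\Sigma$ and factorisations $g_k=h\circ\psi_k$, with $h:\Sigma\to Y$ locally injective and $\psi_1(0)=\psi_2(0)$. Since $\log|\varphi\circ h|$ is unbounded, $\Sigma$ is not compact. So its universal cover is $\C$. Lift the $\psi_k$ to entire functions agreeing at $0$. As $\zeta_{g_k}$ factors through the lift of $\psi_k$, this lift is proper and has a fibre reduced to a point above each point of an open set. So it is affine. Hence $g_k$ is locally injective and $g_2(z)=g_1(az)$. By \eqref{fam}, $a=1$.

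\smallskip
Let $\Lambda=\{g\in\cF:\varphi(g(0))=e^{M+1}\}$, with the normalisation $\zeta_g(0)=M+1$. It is non-empty, and by (ii) it is compact for locally uniform convergence. Fix a distance on it. Let $z_n(g)$ be the point where $\zeta_g=M+1+2i\pi n$. The formula $T^ng=g(\cdot+z_n(g))$ defines the iterates of a homeomorphism $T$ of $\Lambda$.

A periodic point would descend to a cylinder, of finite area by the growth lemma, and would extend to a special sphere. So $T$ has no periodic point. We fix an ergodic invariant probability measure $\mu$. It has no atom.

\subpart{b}{The distance between two nearby curves.}

The bundle $\Lambda^2_\C T^*P^2\otimes\cO(3)$ has zero Chern class, so it has a smooth nowhere vanishing section $\Omega_0$. Put $\sigma=\prod\sigma_i$ and $\Omega=\Omega_0\,\sigma^{-3/d}$. This is a J-bilinear $2$-form on $Y$, defined up to a root of unity. We choose a branch of it along each $g$; the choice only affects constant factors of modulus one. An equation $\Psi$ of a sheet of $g$ is \emph{normalised} if $d\Psi=\Omega(g',\cdot)$ along the sheet.

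From now on $f$ and $g$ denote nearby elements of $\Lambda$. Away from the critical points of $f$, write $f(z)=\exp_{g(w)}\xi$ with $w$ near $z$ and $\xi\perp g'(w)$. Set
\[
S_0(z)=\Omega(g'(w),\xi).
\]
This is $\Psi\circ f$ for a normalised equation $\Psi$, so \eqref{eq} holds for $S_0$. Any other normalised equation gives $S_0(1+O(S_0))$.

To cross the critical points we use finitely many models. By compactness there is $c_0>0$ such that each $f\in\Lambda$ has a \emph{cut}: a level $t(f)\in[0,\pi]$ such that $|f'|\ge c_0$ on the part of the strip where $\im\zeta_f=t(f)$.

Given $f_0\in\Lambda$, take small discs $B$ centred at its critical points in the part $|\im\zeta_{f_0}|\le4\pi$ of its strip, with the doubled discs $2B$ disjoint. By (iii) we may assume the following near $2B$: the map $f_0$ is injective, and in a suitable vertical chart $x\circ f_0$ is a covering branched only at the centre $z_B$. For $g$ near $f_0$, this part of $g$ defines a function $P_g$ as in 1.d).

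Along the annulus $2B\setminus\frac12B$, the function $P_g$ is an equation of the corresponding sheet of $g$. So $dP_g=\chi_g\,\Omega(g',\cdot)$ there, with $\chi_g$ nowhere zero. Let $k_B$ be the winding number of $\chi=\chi_{f_0}$. It is the sum of the vanishing orders of $m-1$ differences of sheets, minus $m-1$, so it is positive. Extend $\chi$ to $2B$ as $(z-z_B)^{k_B}$ times a smooth nowhere vanishing function, and put
\[
S_B=(P_g\circ f)/\chi .
\]
If the discs and a neighbourhood $\mathcal V$ of $f_0$ are small enough, then for $f,g\in\mathcal V$:
\begin{itemize}
\item $|f'|<c_0$ and $|\re\zeta_f|<M$ on each $2B$;
\item $|f'|\ge c$ on the part $|\im\zeta_f|\le4\pi$ of the strip, outside the discs $\frac12B$;
\item $|S_B-S_0|\le\frac12|S_0|$ on each annulus.
\end{itemize}
Fix a finite cover of $\Lambda$ by such \emph{models} $\mathcal V$. Call the pair $(f,g)$ \emph{bad} if, for some model containing $f$ and $g$ and one of its discs, $P_g\circ f$ has fewer than $k_B$ zeros in $\bar B$. In other words, $S_B$ has more poles than zeros. This is an open condition, as one sees by counting zeros on a slightly larger circle.

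\subpart{c}{The contradiction.}

It comes from the two following statements.

\begin{geom}
The space $\Lambda$ is a countable union of closed sets containing no bad pair.
\end{geom}

\begin{anal}
There exist $\epsilon_0,\eta>0$ with the following property. Let $f_j\to f$ and $g_j\to g$ in $\Lambda$, and let $L_j\to\infty$. Suppose that the pair $(T^nf_j,T^ng_j)$ is $\epsilon_0$-close for $0\le n\le L_j$, and bad for at most $\eta L_j$ of these $n$. Then $f=g$. The same holds with $T^{-1}$ in place of $T$.
\end{anal}

Granting them, choose finitely many disjoint compact sets without bad pairs, whose union $\Lambda'$ has measure greater than $1-\eta/10$. Take $\epsilon\le\epsilon_0$ smaller than their mutual distances. Then no $\epsilon$-close pair of $\Lambda'$ is bad. By the theorems of Birkhoff and Egorov, there is a set of positive measure on which, uniformly for large $L$, the orbit lies outside $\Lambda'$ for at most $\eta L/2$ of the times $0,\dots,L$. As $\mu$ has no atom, this set contains pairs $f_j\ne g_j$ whose distance tends to $0$.

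The analytic lemma, applied to constant sequences, shows that the forward orbits of $f_j$ and $g_j$ do not stay $\epsilon$-close for ever. Let $L_j+1$ be the first time at which they separate. Then $L_j\to\infty$. By uniform continuity of $T$, the distance between $T^{L_j}f_j$ and $T^{L_j}g_j$ is bounded below. After extraction, this contradicts the analytic lemma for $T^{-1}$. \qed

\subpart{d}{Proof of the geometric lemma.}

Fix a closed disc containing all the discs $2B$. Fix also a countable family of vertical charts, providing at each point a vertical transverse to any given complex direction.

Cover the critical points of $f\in\Lambda$ in this disc by finitely many small rational discs, each containing just one of them. For each disc, record a chart and integers $m,p,K$ with the following properties. The map $x\circ f$ has a single critical point in the disc, of local degree $m$. Over the disc of radius $1/K$ about the critical value there are $m$ sheets, and the slope and diameter estimates of 1.d) hold with constant $K$. Call this record the \emph{type} of $f$. There are countably many types.

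We claim that $(f,g)$ is not bad when $g$ has the same type as $f$ and is close enough to $f$. Otherwise there are $g_n\to f$ of this type, bad for a fixed disc $B$. Then $S_0$ has negative winding number on a circle slightly larger than $\partial B$. For large $n$, $S_0$ is defined on $2B$ minus small discs around the critical points of $f$, and its zeros count positively. So its winding number is negative around one of these points.

On the corresponding small circle, $S_0=(1+o(1))\,\Omega(f',\partial_y)\,\theta_n$, with $\theta_n$ as in the cusp lemma. The middle factor has winding number $m-1>0$. So $\theta_n$ has negative winding number, which the cusp lemma forbids.

For each type and each $k\ge1$, take the curves of that type for which the claim holds within distance $1/k$. Cut this set into finitely many parts of diameter less than $1/k$. These parts contain no bad pair. Neither do their closures, since badness is open. \qed

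\subpart{e}{Proof of the analytic lemma.}

Drop the index $j$, and suppose that $(T^nf,T^ng)$ is $\epsilon_0$-close for $0\le n\le L$. The idea is to extend $S_0$ to the whole of both ends, where $f$ and $g$ need not be close.

\smallskip
\emph{The ends.} We describe the end $X=\re\zeta>M$, which lies near $C_1$. The other one is symmetric. Here $o(1)$ refers to $X\to\infty$ and is uniform.

In logarithmic coordinates, $\zeta=\log\varphi$ equals $-d_2\ell_1+d_1\ell_2$ at a node of $C_1\cap C_2$, and $-d_2\ell_1$ elsewhere, up to a smooth function of $(x_1,x_2)$. So for $M$ large, $(\zeta,\ell_2)$ are coordinates equivalent to $(\ell_1,\ell_2)$, and $\db\zeta$ satisfies the first estimate of \eqref{log}. The map $(\varphi,\pi_1)$ is a proper local diffeomorphism from $\{|\varphi|>e^M\}\subset Y$ onto $\{|\varphi|>e^M\}\times C_1^*$. The universal cover of (a component of) this region is therefore $\{X>M\}\times\{|w|<1\}$. Locally $w=W(\ell_2)$, where $W$ is holomorphic and univalent on discs of a fixed radius.

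The ends of $f$ and $g$ lift to graphs $w=h_f(\zeta)$ and $w=h_g(\zeta)$. We take $h_g(M+1)=0$ and $h_f(M+1)$ close to $0$. Let $\beta_f$ and $\beta_g$ be the values of $W'$ at the points of these graphs above $\zeta$. By the growth lemma, $|dh_f|\le K|\beta_f|$ and $|dh_g|\le K|\beta_g|$.

Put $\Psi_0=w-h_g(\zeta)$, so that
\[
\db\Psi_0=\db w-\partial_\zeta h_g\,\db\zeta-\partial_{\bar\zeta}h_g\,\overline{\partial\zeta}.
\]
We have $|x_1|\le Ke^{-cX}$ and $|dh_g|\,|dx_2/d\ell_2|\le K|\beta_g||g'|\le K|\beta_g|/X$. By \eqref{log}, the first two terms are thus $O(\beta_g/X)$ within a fixed logarithmic distance of $g$. Evaluating on $g'$, where the left side vanishes, gives $\partial_{\bar\zeta}h_g=O(\beta_g/X)$. Hence $\db\Psi_0=O(\beta_g/X)$ near $g$. Likewise $\partial_{\bar\zeta}h_f=O(\beta_f/X)$.

Along $g$, both $\partial\Psi_0$ and $\db\Psi_0$ kill the tangent line. So $\db\Psi_0=-\nu\,\overline{\partial\Psi_0}$ there, with $\nu=\nu(\zeta)=O(1/X)$. Then $\Psi=\Psi_0+\nu\bar\Psi_0$ is an equation of $g$. After division by a local value of $\beta_g$ where appropriate, all these objects have bounded derivatives of all orders in logarithmic coordinates. Those which are $o(1)$ therefore have derivatives which are $o(1)$. This applies to $\nu$, and then to $\db\Psi/\beta_g$, which moreover vanishes along $g$. We obtain
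\begin{equation}\label{end}
|\db(\Psi\circ f)|\le o(1)\,|\Psi\circ f|
\end{equation}
wherever $f$ is within a fixed logarithmic distance of the point of $g$ above the same $\zeta$.

At the other points, Koebe's theorem gives $|h_f-h_g|\ge c(|\beta_f|+|\beta_g|)$. The bounds on $dh$, $\partial_{\bar\zeta}h$, $\nu$, $d\nu$, together with $\db\zeta_f=O(1/X)$, then give \eqref{end} directly. So \eqref{end} holds on all of $X\ge M+1$, with a bounded coefficient.

Define $\lambda(\zeta)$ by requiring that $\lambda\Psi$ be normalised. Put $\gamma=1-3/d>0$. In a chart, reading $\sigma$ in a local frame,
\[
\Omega=u\,\sigma^\gamma\,\partial\ell_1\wedge\partial\ell_2,\qquad
\partial\zeta\wedge\partial w=(-d_2+o(1))\,W'\,\partial\ell_1\wedge\partial\ell_2,
\]
where $u$ is a smooth nowhere vanishing function of $(x_1,x_2)$. Along $g$ we also have $(\partial\zeta\wedge\partial w)(g',\cdot)=(1+o(1))\,d\Psi$. Hence
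\[
\lambda=-(1+o(1))\,\frac{u\,\sigma^\gamma}{d_2\,\beta_g}\quad\text{along }g.
\]
The logarithm of each factor has bounded derivative, and its $\db$ is $o(1)$ by \eqref{eq}, \eqref{log} and (i). So $S_+=(\lambda\Psi)\circ f$ also satisfies \eqref{end}.

It remains to bound $1/\beta_g$. Near a puncture, the hyperbolic metric of $C_1^*$ is comparable to $|d\ell_2|/(1+|\re\ell_2|)$. Along $g$ we have $|d\ell_2|\le K\min(1,1/(X|x_2|))$. So the hyperbolic speed of $h_g$ is at most $K/\log X$, and this also holds away from the punctures. Join $M+1$ to $\zeta$ by a horizontal, a vertical and a horizontal segment, the vertical one at $X=|\zeta|$. This gives $\log\frac1{1-|h_g|}\le K+o(|\zeta|)$. Since $|\beta_g|\ge c(1-|h_g|)/|\zeta|$, $|\Psi|\le3$ and $|\sigma|\le e^{-X/d_2}$, we conclude that
\begin{equation}\label{decay}
\log|S_+|\le-cX+o(|\zeta|)+K .
\end{equation}
The other end carries a function $S_-$ with the same properties.

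\smallskip
\emph{Gluing.} The cuts of the curves $T^nf$ divide the strip of $f$ into pieces $\Pi_n$. These have bounded diameter and lie at distance $O(1+\sqrt n)$ from $2i\pi n$. For $0\le n\le L$, and $\epsilon_0$ small, choose a model containing $T^nf$ and $T^ng$. Translate its discs by $z_n(f)$. A disc $2B$ cannot meet a cut, so those which meet $\Pi_n$ lie inside it.

On $\Pi_n$, use $S_B$ in these discs, and elsewhere the function $S_0$ of the pair $(T^nf,T^ng)$. Adjacent pieces use the same sheet of $g$, so these functions $S_0$ agree along the cuts. By continuity the lifts $h_f,h_g$ stay close along the pieces, so $|S_\pm-S_0|\le\frac12|S_0|$ where $M+1\le|\re\zeta_f|\le M+2$. Interpolate with cut-off functions there and in the annuli $2B\setminus B$. As the ratios are close to $1$, the differential inequalities survive.

Move the origin to $iK_1$, with $K_1$ a large constant. By \eqref{fam}, for large $L$ we have constructed a function $S$ near the closure of the sector
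\[
\mathcal S=\{0<|z|<L,\ |\arg(z/i)|<3\pi/4\}.
\]
Its only singularities are poles of order at most $k_B$ at the points $z_B$. It satisfies $|\db S|\le A|S|$, where $A$ is bounded in $L^2$ on unit discs and tends to $0$ as $|\re\zeta_f|\to\infty$. In particular $\int_{|z|<r}A=o(r^2)$. By \eqref{decay} and \eqref{fam},
\[
\log|S|\le-c|\re z|+o(|z|)+K+\sum_Bk_B\log^+\frac1{|z-z_B|}.
\]
None of the constants depends on $\eta$.

\smallskip
\emph{The estimate.} Fix a disc $D_*$ centred on the positive real axis, so far out that $\re\zeta_f>M+4$ on it. For $z\in D_*$, let $G$ and $\omega_z$ be the Green function and harmonic measure of $\mathcal S$ at $z$, with $G=0$ outside $\mathcal S$. If $S\not\equiv0$, the similarity principle and Green's formula give
\[
\log|S(z)|\le\int\log|S|\,d\omega_z+\sum_{\text{poles}}G-\sum_{\text{zeros}}G+K\int|\nabla G|\,A .
\]
The map $\xi\mapsto(\xi/i)^{2/3}$ sends $\mathcal S$ onto a half-disc. Hence, for large $|\xi|$ and uniformly in $L$, we have $G(\xi)\le K|\xi|^{-2/3}$, while $|\nabla G(\xi)|$ and the density of $\omega_z$ are at most $K|\xi|^{-5/3}$. Moreover the part of the outer arc where $|\re\xi|\ge L/2$ has harmonic measure at least $cL^{-2/3}$.

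The first term is therefore at most $-cL^{1/3}$ for large $L$, and the last is $o(L^{1/3})$. If the pair at time $n$ is not bad, each disc of $\Pi_n$ contains at least as many zeros as poles. Then $\Pi_n$ contributes at most $K(1+n)^{-5/3}$ to the two sums, which is summable. A bad time contributes at most $K(1+n)^{-2/3}$, so all bad times together contribute at most $K(\eta L)^{1/3}+K$. For $\eta$ small we get $\log|S|\le-cL^{1/3}$ on $D_*$.

As $|\lambda|\ge c$ on $D_*$, the difference $h_{f_j}-h_{g_j}$ tends to $0$ on an open set. So the limits $f$ and $g$ have the same image germ above some $\zeta$. By (iii) they differ by a translation, and the normalisation of $\Lambda$ gives $f=g$. For $T^{-1}$, use the sector opening downwards. \qed

\subpart{f}{Proof of the slope lemma.}

We return to the original Brody curve $f$, and suppose that the slope vanishes for every pair of components. The area of $f$ is infinite, since otherwise $f$ extends to a special sphere.

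Let $\cE(z)$ be the sum in \eqref{cauchy} for $w=0$. By the similarity principle we may choose the frame $e$ so that $s_{C_1}=e^E$. The vanishing of the slopes then gives
\[
v_i=d_iH+O(1+\cE)\quad\text{for all }i .
\]
In particular $-K(1+\cE)\le H\le K(1+|z|)$. Let $N(R)=\max_{|z|\le R}H$. Since the area is infinite, $N(R)/\log R\to\infty$. Let $R_n$ maximise $N(R)R^{-5/4}$ on $[n,\infty)$, and put $N_n=N(R_n)$. Then $N(tR_n)\le t^{5/4}N_n$ for $t\ge1$.

Fix $t$, and let $|z|\le R=tR_n$. Jensen's formula bounds the dyadic sum $\sum_{r\le R}\cA(z,r)$ by $K(N(3R)+\cE(z))$, and likewise at the origin. For $r>R$ we have $\cA(z,r)\le KN(4r)$. By Cauchy--Schwarz, $\cE(z)\le K_t\sqrt{(N_n+\cE(z))\log R_n}$. Hence
\[
\cE=O\big(\sqrt{N_n\log R_n}\big)=o(N_n)\quad\text{on }|z|\le tR_n .
\]

Let $\epsilon_n\to0$ slowly. On the part of this disc where $H>\epsilon_nN_n$, all the $v_i$ are large. So $q=2$, and $f$ is there close to a node. For each node $p$, let $U_{p,n}(z)$ equal $H(R_nz)/N_n-\epsilon_n$ on the part mapped close to $p$, and $0$ elsewhere. These functions are continuous, subharmonic and at most $t^{5/4}$ on $|z|<t$. Their positivity sets are disjoint.

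By the Denjoy--Carleman--Ahlfors estimate \cite[Ch.~8]{Ha}, if three such functions have maximum at least $c$ on $|z|\le2$, one of them reaches $c't^{3/2}$, where $c'$ depends only on $c$. This is impossible for large $t$. So, after extraction, there are two nodes $p_1\ne p_2$ with the following property: at each point of the circle $|z|=2R_n$, either $H\le o(N_n)$ or $f$ is close to $p_1$ or $p_2$.

We now find a sum $Q$ of J-lines and smooth J-conics, of total degree $k$, such that $v_Q=\sum_{D\subset Q}v_D$ satisfies
\begin{equation}\label{test}
v_Q\ge(k+1)H-o(N_n)\quad\text{on }|z|=2R_n .
\end{equation}
If $d_1,d_2\ge2$, take the J-line through $p_1$ and $p_2$. Near these points $|\sigma_Q|\le K(|\sigma_1|+|\sigma_2|)$, which gives \eqref{test}.

Otherwise, say $d_1=1$ and $d_2\ge4$. Through any five points passes a J-cycle of degree $2$, that is, a smooth conic or a sum of two lines \cite{Gr}. Let five points of $C_2$ tend to $3p_1+2p_2$. The limit cycle meets $C_2$ with multiplicity at least $3$ at $p_1$ and at least $2$ at $p_2$. Add the cycle obtained from $2p_1+3p_2$, so that $k=4$. A component $D$ meeting $C_2$ with multiplicity $m$ at $p_i$ satisfies $|\sigma_D|\le K(|\sigma_2|+|\sigma_1|^m)$ near $p_i$. So $v_D\ge\min(4,m)H-o(N_n)$ there, and \eqref{test} follows.

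The curve $f$ lies in no component $D$ of $Q$, since by Picard's theorem $D$ would be a special sphere. Thus $s_D=e^EF$ with $F\not\equiv0$ entire, and the circle means of $\log|F|$ are bounded below. So the mean of $v_Q$ on $|z|=2R_n$ is at most $k$ times that of $H$, plus $o(N_n)$. By \eqref{test}, the mean of $H$ is at most $o(N_n)$. But $H$ is subharmonic, is at least $-o(N_n)$, and reaches $N_n$ in $|z|\le R_n$. Its mean is therefore at least $N_n/3-o(N_n)$, a contradiction. \qed

\section{The corollaries}

\begin{proof}[Proof of Corollary 1]
A special sphere $h$ gives the entire curve $h\circ\exp$ in $Y$, so $Y$ is not hyperbolic. If $Y$ is not hyperbolically embedded, Brody's lemma and the Fact give a Brody curve in $Y$, and the theorem gives a special sphere.
\end{proof}

\begin{proof}[Proof of Corollary 2]
The case $d\le4$ was treated at the start of \S1. Openness follows from Brody's lemma and the proof of the Fact, as in \cite{DI}. It remains to show that almost every configuration has no special sphere. Factoring out multiple covers, we need only consider simple ones.

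We recall automatic transversality \cite{Gr,HLS,Ba}. The configurations form a manifold $\mathcal M$. Its tangent vectors are tuples $\nu=(\nu_i)$, with $\nu_i$ in the kernel of the normal Cauchy--Riemann operator of $C_i$. Requiring $\nu_i$ to vanish on an effective divisor of degree $k\le3d_i-1$ imposes exactly $2k$ real conditions. In particular $\nu_i$ can be chosen with vanishing order exactly $0$, or exactly $1$, at a given point.

Fix the degree $n$ of $h$ and its contact orders $e_i$ with the $C_i$ at $0$ and at $\infty$. The pairs $(C,h)$ are locally the zeros of a smooth Fredholm map, consisting of the Cauchy--Riemann operator and the relevant jets of the $\sigma_i\circ h$. Near a zero where the linearisation has an $r$-dimensional kernel, all zeros lie in an $r$-dimensional submanifold whose tangent spaces contain their kernels. Cover the zeros with $r$-dimensional kernel by countably many such submanifolds, for each $r$, and apply Sard's theorem to the projections to $\mathcal M$.

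For almost every $C$ we get the following. For every simple special sphere $h$ and every $\nu$, there is a solution $\xi$ of the linearised Cauchy--Riemann equation along $h$ which preserves the contacts to first order. In the charts of 1.b), with a local coordinate $t$ at $0$ or $\infty$, this gives for $C_1$
\begin{equation}\label{lin}
\partial x_1(h')\asymp t^{e_1-1},\qquad \partial x_1(\xi)=\nu_1(x_2\circ h)+O(t^{e_1}),
\end{equation}
and similarly for the other components. We show that this is impossible.

Suppose $n=1$. The fields $\xi$ form a real space of dimension $10$, hence $8$ modulo the reparametrisations fixing $0$ and $\infty$. So for all $\nu$ in a subspace of codimension at most $8$, \eqref{lin} forces each $\nu_i$ to vanish on the intersection divisor of $C_i$ with the line. But this imposes $2d\ge10$ conditions.

Suppose $n\ge2$. Intersecting with a J-line through $h(0)$ and $h(\infty)$ shows that the multiplicities of $h$ at these points satisfy $m_0+m_\infty\le n$. Let $C_1$ have the smallest degree, so that $d'=d-d_1\ge3$, and take $\nu_i=0$ for $i\ne1$. The section $dh\wedge\xi$ of $T^*P^1\otimes h^*\Lambda^2_\C TP^2$ satisfies the similarity principle. Indeed $h'$ and $\xi$ solve the same linear equation, whose antilinear term is a multiple of the Nijenhuis tensor $N(\cdot,h')$, and $N(\xi,h')=O(h'\wedge\xi)$. So this section either vanishes identically or has exactly $3n-2$ zeros. Locally it is
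\[
\partial x_1(h')\,\partial x_2(\xi)-\partial x_2(h')\,\partial x_1(\xi).
\]
At $0$ or $\infty$, let $e'$ be the total contact order with the components other than $C_1$. By \eqref{lin}, the section vanishes there to order at least $e'-1$. These two bounds add up to $nd'-2$. There are two cases.

First, suppose that at one of the two points $e_1$ exceeds the multiplicity $m$. If this point is not a node, choose $\nu_1$ non-zero there; the order is then exactly $m-1\ge0=e'$. If it is a node, then $e'=m$; choose $\nu_1$ with a simple zero there, and the order is exactly $2e'-1\ge e'$. Either way the section is not identically zero and has at least $nd'-1>3n-2$ zeros.

Otherwise $nd_1\le m_0+m_\infty\le n$. Then $d_1=1$, $d'\ge4$, and both points lie on $C_1$. One of them is a node. Choosing $\nu_1$ non-zero there makes the order exactly $e'-1$. So the section is not identically zero and has at least $4n-2$ zeros. Both cases are absurd.
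\end{proof}

\noindent\textbf{Remark.} Reducibility is used to obtain the function $\varphi$, and with it two ends which both tend to $C$. For an irreducible curve, a Brody curve could be nearly constant on large regions inside $Y$. There we control neither its cusps nor the poles of $S$, and this case remains open.

\begin{thebibliography}{99}
\bibitem{AL} M. Audin and J. Lafontaine (eds.), \emph{Holomorphic curves in symplectic geometry}, Progr. Math. 117, Birkh\"auser, 1994.
\bibitem{Ba} J.-F. Barraud, Courbes pseudo-holomorphes \'equisinguli\`eres en dimension 4, \emph{Bull. Soc. Math. France} 128 (2000), 179--206.
\bibitem{BD} F. Berteloot and J. Duval, Sur l'hyperbolicit\'e de certains compl\'ementaires, \emph{Enseign. Math.} 47 (2001), 253--267.
\bibitem{BL} M. Boyle and D. Lind, Expansive subdynamics, \emph{Trans. Amer. Math. Soc.} 349 (1997), 55--102.
\bibitem{Ch} X. Chen, On algebraic hyperbolicity of log surfaces, arXiv:math/0103084.
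\bibitem{CD} B. F. P. da Costa and J. Duval, Sur les courbes de Brody dans $P^n(\C)$, \emph{Math. Ann.} 355 (2013), 1593--1600.
\bibitem{DI} R. Debalme and S. Ivashkovich, Complete hyperbolic neighborhoods in almost-complex surfaces, \emph{Internat. J. Math.} 12 (2001), 211--221.
\bibitem{DL} G. Dethloff and S. Lu, Logarithmic surfaces and hyperbolicity, arXiv:math/0406287.
\bibitem{DSW} G. Dethloff, G. Schumacher and P.-M. Wong, On the hyperbolicity of the complements of curves in algebraic surfaces: the three component case, arXiv:alg-geom/9312008.
\bibitem{D1} J. Duval, Un th\'eor\`eme de Green presque complexe, \emph{Ann. Inst. Fourier} 54 (2004), 2357--2367.
\bibitem{D2} J. Duval, An elliptic second main theorem, arXiv:1810.03830.
\bibitem{Er} A. Eremenko, Brody curves omitting hyperplanes, \emph{Ann. Acad. Sci. Fenn. Math.} 35 (2010), 565--570.
\bibitem{Gr} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985), 307--347.
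\bibitem{Ha} W. K. Hayman, \emph{Subharmonic functions}, vol. 2, Academic Press, 1989.
\bibitem{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, \emph{J. Geom. Anal.} 7 (1997), 149--159.
\bibitem{HWX} L. Hou, P. Wang and S.-Y. Xie, Invariant two-jets and effective hyperbolicity for complements of two plane curves, arXiv:2608.22714.
\bibitem{HC} D. T. Huynh and Y. Chen, On the value distribution theory of $J$-holomorphic Brody curves, arXiv:2611.37427.
\bibitem{Ko} \emph{Kobayashi Hyperbolicity Conjecture}, preprint, arXiv:2612.13488.
\bibitem{KO} B. Kruglikov and M. Overholt, Pseudoholomorphic mappings and Kobayashi hyperbolicity, \emph{Diff. Geom. Appl.} 11 (1999), 265--277.
\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{NWY} J. Noguchi, J. Winkelmann and K. Yamanoi, Degeneracy of holomorphic curves into algebraic varieties, arXiv:math/0507122.
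\bibitem{Ro} E. Rousseau, Logarithmic vector fields and hyperbolicity, \emph{Nagoya Math. J.} 195 (2009), 21--40.
\bibitem{Sa} B. Saleur, Un th\'eor\`eme de Bloch presque complexe, \emph{Ann. Inst. Fourier} 64 (2014), 401--428.
\bibitem{XZ} S.-Y. Xie and S. Zhao, Kobayashi hyperbolicity of general surfaces via the Poincar\'e problem, arXiv:2609.06644.
\end{thebibliography}

\end{document}
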